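# Fully indexable dictionaries with optimal query time down to subpolynomial redundancy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We store an $n$-element subset of a universe of size $U\le 2^w$ in $\log\binom Un+n/w^{t}+O(2^{w^{\varepsilon}})$ bits on a word RAM, for any $t\ge1$ and any constant $\varepsilon>0$. Select takes $O(t)$ time, and rank takes $O(t)$ time plus one predecessor search. For polynomial universes this matches the known lower bounds for every redundancy between $2^{(\log n)^\varepsilon}$ and $n$. At query time $O(\log n/\log\log n)$, it lowers the best known redundancy from $n^{1-o(1)}$ to $n^{o(1)}$.

## 1. Introduction

A *fully indexable dictionary* (FID) stores a bit vector of length $U$ with $n$ ones. The query rank$(x)$ counts the ones in the first $x$ positions. The queries select$(i)$ and select$_0(i)$ locate the $i$-th one and the $i$-th zero. A structure of $\log\binom Un+R$ bits has *redundancy* $R$. Logarithms are binary. We use a word RAM with $w\ge\log U$ bits per word, multiplication and division.

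### Previous results

The best upper bounds, for $w=\Theta(\log U)$, are the following.

* Pătraşcu [Păt08] achieves time $O(t)$ and redundancy $U/(\log U/t)^{\Omega(t)}+\tilde O(U^{3/4})$.
* For $U=n^{1+\Theta(1)}$ and $t\le\log n/\log\log n$, Liang and Zhou [LZ25] achieve time $O(t+\log\log n)$ and redundancy $n/(\log n/t)^{\Omega(t)}$. For select alone their time is $O(t)$.
* For rank only, Yu [Yu19] achieves time $O(t)$ with $U+U/(\log U)^{\Omega(t)}+U^{1-c}$ bits, for some constant $c>0$. In the cell-probe model he needs $U+\lceil U/w^{\Omega(t)}\rceil$ bits. He does not compress sparse vectors.

Later work [KLZ25, Dom26] is mainly about dynamic FIDs and does not improve these bounds.

There are two lower bounds. Pătraşcu and Viola [PV10] show that $t$ probes force $R\ge n/w^{O(t)}$. They prove this for rank on dense vectors and extend it to select and to sparse vectors.

Pătraşcu and Thorup [PT06] determine the optimal time for predecessor search in $O(n)$ words. With $\lg x=\lceil\log(x+2)\rceil$, $\ell=\lceil\log U\rceil$ and $a=\lg w$, it is, up to constant factors,
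$$
\mathrm{pred}(n,U)=1+\min\left\{\log_w n,\ \lg\frac{\ell-\log n}{a},\ \frac{\lg\frac\ell a}{\lg\left(\frac a{\lg n}\lg\frac\ell a\right)},\ \frac{\lg\frac\ell a}{\lg\left(\lg\frac\ell a\big/\lg\frac{\lg n}a\right)}\right\}.
$$
For $U=n^{1+\Theta(1)}$ and $w=\Theta(\log n)$, this is $\Theta(\log\log n)$.

The bound of [LZ25] matches these lower bounds for $t\le\log^{0.99}n$. However, its redundancy is $n^{1-o(1)}$ throughout its range.

### New results

**Theorem 1.** Fix $\varepsilon>0$. For all $1\le n\le U\le2^w$ and every integer $t\ge1$, there is a word-RAM FID that uses
$$\log\binom Un+\frac n{w^t}+O(w^3)\ \text{ bits},$$
plus a table of $O(2^{w^\varepsilon})$ bits that depends only on $w$ and $\varepsilon$. It answers select in time $O(t)$, and rank and select$_0$ in time $O(t+\mathrm{pred}(n,U))$. Queries are deterministic, and these bounds hold in the worst case. The structure can be built in expected time $2^{O(w)}$.

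In the cell-probe model, the same query times are achieved with $\log\binom Un+n/w^t+O(w)$ bits and no table.

**Corollary 2.** Let $U=n^{1+\Theta(1)}$ and $w=\Theta(\log n)$, and fix $\varepsilon>0$. For every redundancy $2^{(\log n)^\varepsilon}\le R\le n$, tables included, the optimal query time of an FID on the word RAM is
$$\Theta\left(\log\log n+\frac{\log(n/R)}{\log\log n}\right).$$

*Proof.* Apply Theorem 1 with $\varepsilon/2$ and $t=\lceil\log_w(2n/R)\rceil$. The lower bound is the maximum of [PT06] and [PV10], as in [LZ25]. ∎

Theorem 1 improves the main theorem of [LZ25] in three ways. It replaces the base $\log n/t$ by $\log n$, it reaches redundancy $n^{o(1)}$, and it covers all densities. For dense vectors, where $\mathrm{pred}=O(1)$, it also improves Yu's RAM bound: it supports select, and the term $U^{1-c}$ becomes $2^{(\log U)^\varepsilon}$.

We do not remove the table on the RAM. Our cell-probe bound stops at $O(w)$ redundant bits, while Yu's reaches one bit for rank. Preprocessing is polynomial for $w=O(\log n)$, but far from linear.

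### Approach and credit

Suppose a sampler outputs each of $N$ inputs with probability about $1/N$. Among somewhat more than $N$ pseudorandom tapes, one should produce our input, and the index of that tape is an encoding. We make this idea local.

We sample the input down a tree of degree $w^{\Omega(1)}$. Each node obtains its random bits by hashing a seed from its parent together with short, overlapping windows of memory. A second-moment argument shows that some memory content reproduces the input and makes every root-to-leaf path fast. Memory sizes need only be accurate to $O(w)$ bits. High-precision arithmetic is needed only in rare rejection tests, which is why small tables suffice.

Several ingredients come from earlier work.

* Overlapping seed windows come from Consensus coding [LSWZ25]; see also [RZ26].
* Making prefix sums nearly independent by conditioning on a short message is Yu's idea [Yu19]. We replace his tensor decomposition by rejection sampling, using the squeeze and series methods [Dev86].
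* Our seeds play the role of Pătraşcu's spillovers [Păt08].
* Paying for irregular inputs out of their low entropy follows [LZ25].
* Viola [Vio23] uses the opposite reduction, from data structures to samplers, to prove lower bounds.

## 2. Preliminaries

We may assume that $\varepsilon\le1$, that $w$ is sufficiently large, and that $t\le\lceil\log_wn\rceil+1$. Constants may depend on $\varepsilon$ unless they are called absolute. Put
$$B=\lfloor w^{\varepsilon/5}\rfloor,\qquad Q=2^{B^3},\qquad\delta=Q^{-3},\qquad\zeta=2^{-3w}.$$
Then $w^{O(B^2)}=Q^{o(1)}$ and $\delta^{-O(B)}=2^{O(B^4)}=2^{o(w^\varepsilon)}$. Every table below has $2^{O(B^4)}$ entries of $O(w)$ bits.

We use the following standard tools.

* Arithmetic and most-significant-bit computations on $O(w)$-bit integers take constant time.
* A fusion tree on $k$ keys uses $O(k)$ words and has query time $O(1+\log_wk)$. Any $B$ fixed bit positions of an $O(w)$-bit integer can be packed into $O(B^4)$ bits in constant time, using precomputed constants [FW93].
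* There are pairwise independent hash functions between $O(w)$-bit strings, with uniform outputs, $O(w)$-bit descriptions and constant evaluation time [Die96].
* A distribution whose probabilities are multiples of $2^{-7w}$ can be sampled exactly from $7w$ random bits in constant time. This uses an alias table of size linear in the support [Wal77].
* The logarithm of an $O(w)$-bit integer can be computed to $O(w)$ bits in $(\log w)^{O(1)}$ word operations, by the arithmetic-geometric mean [Bre76].

The number of sequences of $k\ge1$ nonnegative integers with sum $x$ is $N(k,x)=\binom{x+k-1}{k-1}$. Define
$$H(k,x)=(k+x)\log(k+x)-k\log k-x\log x,$$
$$\Lambda_\gamma(k,x)=k\log(1+\gamma)+x\log(1+1/\gamma)\qquad(\gamma>0).$$
The function $H$ is monotone, concave and homogeneous, hence superadditive. The linear function $\Lambda_\gamma$ is tangent to it along $x=\gamma k$. Taylor's formula in $x$ gives
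$$
K_\gamma(k,x):=\Lambda_\gamma(k,x)-H(k,x)=(x-\gamma k)^2\log e\int_0^1\frac{(1-\theta)k}{z_\theta(z_\theta+k)}\,d\theta\ \ge0,\tag{1}
$$
where $z_\theta=(1-\theta)\gamma k+\theta x$.

Let $\eta=\log N-H$. With $\psi(z)=\log(z!\,e^z/z^z)$,
$$\eta(k,x)=\log\frac k{k+x}+\psi(k+x)-\psi(k)-\psi(x).$$
For $z\ge1$ we have $0\le\psi(z+1)-\psi(z)\le\log(1+1/z)$. So $|\eta|=O(w)$ for all arguments we use. Also, changing $k,x\ge1$ by factors $1+O(\theta)$, for small $\theta$, changes $\eta$ by $O(\theta)$.

We also need
$$N(k,x)\,2^{-\Lambda_\gamma(k,x)}\le\min\{1,\ 3/(\gamma\sqrt k)\}.\tag{2}$$
The left side is a negative binomial probability. For $k=1$ it is at most $1/(1+\gamma)$. For $k\ge2$ it is at most $2^{\eta(k,x)}\le\sqrt{2k}/(x+1)$, by Stirling's formula. The ratio of consecutive terms shows that a maximizing $x$ has $x+1\ge(k-1)\gamma\ge k\gamma/2$. This proves (2).

## 3. Cutting the input into regular segments

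Cut the vector into $n'=\lceil n/w^{t+2}\rceil$ *blocks*, each containing $w^{t+2}$ ones, except that the last may contain fewer. For a string $Y$ with $k$ ones and $x$ zeros, write $H(Y)=H(k,x)$.

Let $\kappa=C_0w$, where $C_0$ is an absolute constant fixed in Section 7. Partition each block into *segments* $Y$ so as to minimize $\sum_Y(H(Y)+\kappa)$. Comparing with the trivial partitions and using superadditivity,
$$\sum_{\text{all segments }Y}(H(Y)+\kappa)\le H(n,U-n)+\kappa n'\le\log\binom Un+O(wn').\tag{3}$$
Two adjacent all-zero segments would be merged, so a block has at most $2w^{t+2}+1$ segments.

A constant segment needs no encoding. Consider any other segment. Complement it if it has more ones than zeros, and then append a one. Write the result as $0^{g_1}1\cdots0^{g_{m_0}}1$ and call the $g_j$ its *gaps*. Put
$$F(a)=g_1+\dots+g_a,\quad\gamma=F(m_0)/m_0\ge\tfrac12,\quad\alpha=\log(1+\gamma),\quad\beta=\log(1+1/\gamma).$$

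**Lemma 3.** Suppose a run of $m$ consecutive gaps has sum $s$.

(a) $0\le\alpha m+\beta s-\log N(m,s)=O(w)$.

(b) $\beta s\le4m+O(w)$ and $m\le9s+O(w)$.

(c) If its first $a$ gaps have sum $T$, then
$$\mathrm{Loss}(a,T):=H(m,s)-H(a,T)-H(m-a,s-T)=O(w).$$

*Proof.* By minimality, cutting a segment into at most four pieces lowers the total value of $H$ by at most $3\kappa$. Complementing preserves $H$. Appending a one raises $H$ of the whole by $O(w)$ and does not lower it on any piece. So such cuts of the modified string lose $O(w)$.

For (c), cut at both ends of the run and after its $a$-th gap, and use superadditivity.

Now cut only at the two ends. On the whole string $H=\Lambda_\gamma$, and $\Lambda_\gamma$ is additive. So the loss is the sum of the nonnegative values $K_\gamma$ of the pieces. Hence $K_\gamma(m,s)=O(w)$. Together with $|\eta|=O(w)$ and (2), this gives (a).

It also gives $\alpha m+\beta s\le\Lambda_{\gamma'}(m,s)+O(w)$ for every $\gamma'>0$. For the first part of (b), take $\gamma'=4\gamma$ and use $\log(1+4\gamma)\le\alpha+2$ and $\log(1+1/(4\gamma))\le\beta/2$. For the second part, take $\gamma'=1/4$. Since $\alpha\ge\log1.5$, we get $m\log1.2\le s\log5+O(w)$. ∎

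**The tree.** The root consists of all $m_0$ gaps, and each leaf is a single gap. A node with $m\ge2$ gaps has $b=\min(B,m)$ children. Child $i$ receives gaps $a_{i-1}+1,\dots,a_i$, where $a_i=\lfloor im/b\rfloor$. It thus has $k_i=a_i-a_{i-1}\ge m/(2B)$ gaps.

A node at depth $d$ has $\lfloor m_0/B^d\rfloor$ or $\lceil m_0/B^d\rceil$ gaps. The height is $h=\lceil\log_Bm_0\rceil=O(t)$.

Let $s$ be the sum of a node's gaps. Its *true split* is $(T_0,\dots,T_b)$, where $T_i$ is the sum of its first $a_i$ gaps. Thus $T_0=0$ and $T_b=s$. For any candidate split we write $x_i=T_i-T_{i-1}$.

**Queries.** For $\chi\in\{0,1\}$, let $\mathrm{search}_\chi(x)=\max\{a:F(a)+\chi a\le x\}$. In the modified string:

* the $a$-th one is at position $F(a)+a$;
* rank$(x)=\mathrm{search}_1(x)$;
* the $j$-th zero is at position $j+\mathrm{search}_0(j-1)$.

So every query in a segment is one descent of its tree. At each node we must read $O(1)$ values $T_i$, and possibly locate a number among the values $V_i=T_i+\chi a_i$.

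## 4. Sampling the split of one node

Consider pairs $(m,s)$ with $m\ge2$, $s\ge0$ and $m+s\le2^w+1$. Call a pair *tiny* if $m+s<\delta^{-24}$. Call it *admissible* if it is tiny or $m\le10s$. By Lemma 3(b), every internal node is admissible.

For a uniformly random sequence of $m$ gaps with sum $s$, a split has probability
$$P=\frac{\prod_iN(k_i,x_i)}{N(m,s)},$$
with $P=0$ if some $x_i<0$.

### 4.1 Sketches

The *type* of $(m,s)$ consists of the bit lengths and the leading $24\log(1/\delta)$ bits of $m$ and $s$. It determines $b$, and it determines a tiny pair exactly.

For tiny types put $\Delta=1$. Otherwise put $\sigma=s/\sqrt m$ and $\Delta=\delta^{11}2^{|s|-1-\lceil|m|/2\rceil}$, where $|\cdot|$ here denotes bit length. Since $\sigma^2\ge s/10\ge\delta^{-24}/110$, the number $\Delta$ is a power of two with
$$1\le\delta^{11}\sigma/4\le\Delta\le\delta^{11}\sigma.$$

We consider splits of the form
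$$T_i=\lfloor a_is/m\rfloor+\Delta c_i+r_i,\qquad0\le r_i<\Delta,\tag{4}$$
with integers $c_i,r_i$ and $c_0=c_b=r_0=r_b=0$. We require $|c_i|\le s$ for tiny types and $|c_i|\le w\delta^{-11}$ otherwise. The vector $c$ is the *sketch*. A split has at most one representation (4). There are $2^{O(B^4)}$ types and sketches.

Fix a type. A *realization* of a sketch $c$ is an admissible pair of that type together with a vector $r$. For each realization put
$$p=\Delta^{b-1}P,\qquad p^*=\max(p,2^{-4w}).$$
Call $c$ *crowded* if the type is not tiny and some realization has $x_i<\delta^3s$ for some $i$.

The *hint* of a split records, for each $\chi$ and $i$, the most significant bit position at which $V_{i-1}$ and $V_i$ differ, or that they are equal. We encode hints as bit strings of a fixed length. The number of such strings is $\Gamma=w^{O(B)}$.

**Lemma 4.**

(a) Every true split has the form (4). For every admissible pair, $Z:=\Delta^{1-b}\sum_{c,r}p^*$ lies in $[1-\zeta,1+\zeta]$.

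(b) If $m\ge w^4$, no sketch is crowded.

(c) Each type has a distribution $q$ on its sketches, with probabilities that are multiples of $2^{-7w}$, such that every realization satisfies
$$(1-\delta/4)\,q(c)\le p^*\le(1+\delta/4)\,q(c)\quad\text{if $c$ is not crowded},$$
$$\Gamma p^*\le(1+\delta/4)\,q(c)\quad\text{if $c$ is crowded}.$$

*Proof.* (a) For a tiny pair, (4) covers all splits with $P>0$. For any other pair,
$$\mathrm{Loss}(a,T)=K_{s/m}(a,T)+K_{s/m}(m-a,s-T).$$
Apply (1) to the side with $k\ge m/2$ gaps, using $z_\theta\le s$ and $z_\theta+k\le11s$. This gives
$$\mathrm{Loss}(a,T)\ge\frac{(T-as/m)^2}{44\sigma^2}.$$
A split not covered by (4) has $|T_i-a_is/m|\ge w\sigma/5$ for some $i$, and hence loss $\Omega(w^2)$. By Lemma 3(c), it is not a true split.

Moreover, under $P$ we have $\Pr[T_i=T]=2^{-\mathrm{Loss}(a_i,T)+O(w)}$. So the uncovered splits have total probability $2^{-\Omega(w^2)}$. Finally, replacing $p$ by $p^*$ adds at most $2^{O(B^4)-4w}\le\zeta$ to $Z$.

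(b) Assume the type is not tiny. Put $\mu_i=k_is/m\ge s/(2B)$ and $d_i=x_i-\mu_i$. By (4),
$$|d_i-\Delta(c_i-c_{i-1})|\le2\Delta,\qquad|d_i|\le3w\sigma.\tag{5}$$
If $m\ge w^4$, then $x_i\ge s/(2B)-3s/w\ge\delta^3s$.

(c) *Uncrowded sketches.* We show that $p^*$ varies by a factor $1+o(\delta)$ over the realizations of an uncrowded sketch. For tiny types there is only one realization, so assume the type is not tiny.

Over the realizations of any one sketch, each of $m,s,k_i,\mu_i$ varies by a factor $1+O(B\delta^{24})$. By (5), $d_i$ varies by $O(\delta^{11}\sigma)$. Hence $x_i$ varies by $O(\delta^{11}s)$. If the sketch is uncrowded, $x_i$ therefore varies by a factor $1+O(\delta^8)$.

We have
$$\log P=\sum_i\big(\eta(k_i,x_i)-K_{s/m}(k_i,x_i)\big)-\eta(m,s).$$
Each $\eta$ term varies by $O(\delta^8)$. In formula (1) for $K_{s/m}(k_i,x_i)$, the number $z_\theta$ is a convex combination of $\mu_i$ and $x_i$, and both are at least $\delta^3s$. So the integral is at most $m/(\delta^3s)^2=\delta^{-6}\sigma^{-2}$, and it varies by a factor $1+O(\delta^8)$.

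The factor $d_i^2$ is at most $9w^2\sigma^2$ and varies by $O(w\delta^{11}\sigma^2)$. Thus each $K$ term varies by $O(w^2\delta^2)$. So $\log p^*$ varies by $O(Bw^2\delta^2)=o(\delta)$.

*Crowded sketches.* Here $m<w^4$. Suppose a crowded sketch has a realization with $p>0$. For some $i$, one realization has $x_i<\delta^3s$ and one has $x_i\ge0$. Hence $|x_i|\le2\delta^3s$ in all realizations.

This confines $c_i-c_{i-1}$ to $O(\delta^3s/\Delta)$ values. Each coordinate of $c$ has at most $3ws/\Delta$ values. So there are $O(B\delta^3)(3ws/\Delta)^{b-1}$ such sketches.

By stars and bars, $P$ is at most the probability that a random $(m-1)$-subset of an $(s+m-1)$-set contains $b-1$ given points. Thus $p\le(\Delta m/s)^{b-1}$. The maxima of $p$ over realizations, summed over all crowded sketches, therefore total at most $\delta^3w^{O(B)}$.

*The distribution.* Let $\bar p(c)$ be the maximum of $p^*$ over the realizations of $c$, multiplied by $\Gamma$ if $c$ is crowded. Crowded sketches contribute at most $\Gamma(\delta^3w^{O(B)}+\zeta)=o(\delta)$ to $\sum_c\bar p(c)$. By (a) and the estimate for uncrowded sketches, $\sum_c\bar p(c)=1\pm o(\delta)$.

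Normalize $\bar p$, and round its values to multiples of $2^{-7w}$ while keeping total one. Rounding changes each value by a factor $1\pm O(\zeta)$. The result is the required $q$. ∎

**Lemma 5.** Suppose we are given $(m,s)$, the sketch of the true split, and constant-time access to each $T_i$. If the sketch is crowded, suppose we also have the true hint. Then for $0\le x<V_b$, the largest $i$ with $V_i\le x$ can be found in constant time.

*Proof.* For a tiny type, use a table.

For any other uncrowded sketch, the type and sketch determine each ratio $V_i/V_b$ to within $O(\delta^{11})$. Consecutive ratios differ by at least $\delta^3/11$. A table indexed by the type, the sketch, $\chi$ and $\lfloor\delta^{-4}x/V_b\rfloor$ therefore gives the answer to within one. Exact comparisons finish the search.

For a crowded sketch, use the fusion-node search [FW93]. The hint determines the compacted binary trie of the distinct $V_i$, including its at most $B$ branching positions. A table indexed by the hint supplies the constants that pack those bits of $x$. A second lookup gives an $i$ for which $V_i$ has a longest common prefix with $x$. The answer is then determined by the hint, $i$, the length of that prefix, and the comparison of $x$ with $V_i$. A third lookup returns it. ∎

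### 4.2 The sampler

Call a segment *short* if $h\le B^2$, and *tall* otherwise. Each internal node has a parameter
$$\phi=\begin{cases}0&\text{in a short segment},\\ \delta&\text{in a tall segment, if }m\ge w^4,\\ 1&\text{in a tall segment, if }m<w^4.\end{cases}$$

The sampler makes independent *attempts* until one is accepted. It outputs the split and hint string of that attempt.

An attempt draws $c\sim q$, a uniform $r$, a uniform hint string, and a uniform real $u\in[0,1)$. Put
$$f=\frac{p^*}{(1+\delta/4)\,q(c)}\in[2^{-4w-1},1],\qquad u'=\max(u,2^{-5w}).$$
If $u<1-\phi$, the attempt is accepted at once, without reading $r$ or computing $f$.

Otherwise the attempt runs in *stages*. Stage $j=1,2,\dots$ estimates $\ln(u'/f)$ to within $\delta^j$. It accepts if the estimate is below $-\delta^j$, rejects if the estimate is above $\delta^j$, and otherwise continues.

Let $J$ be the total number of stages over all attempts. The sampler aborts rather than exceed $J_{\max}=\lceil3w/B^3\rceil$ stages. Thus it makes at most $J_{\max}+1\le w$ attempts. Since $\delta^{J_{\max}}\ge2^{-10w}$, it reads only the first $O(w)$ bits of each $u$.

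**A stage takes $O(B^2)$ time**, given constant-time access to each $r_i$. The number $\ln((1+\delta/4)q(c))$ is tabulated. If $p>0$, then $\ln p$ is $(b-1)\ln\Delta$ plus a signed sum of $O(B)$ terms $\ln z!$. For $z<1/\delta$ these terms are tabulated. For larger $z$ we use Stirling's series
$$\ln z!=(z+\tfrac12)\ln z-z+\tfrac12\ln2\pi+\sum_{i=1}^j\frac{\mathsf B_{2i}}{2i(2i-1)z^{2i-1}}+\mathcal R_j,$$
where the $\mathsf B_{2i}$ are Bernoulli numbers. The remainder is bounded by the first omitted term, so $|\mathcal R_j|\le(2j)!\,\delta^{2j+1}\le\delta^{j+1}$.

The coefficients have magnitude $2^{o(w)}$ and are tabulated, so $O(w)$-bit fixed-point arithmetic suffices. The first stage of an attempt computes all logarithms, in time $B(\log w)^{O(1)}$. Each stage adds one term to each series, in time $O(B)$.

Call the sampler's output *correct* if it is the true split and, when $J=0$ and the sketch is crowded, the hint is also the true one. Put $\delta_*=\delta$ for short segments and $\delta_*=3\zeta$ for tall ones.

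**Lemma 6.** Fix a node, and let $p^*$ refer to its true split. There are $\nu_0,\dots,\nu_{J_{\max}}\ge0$ such that
$$\Pr[\text{correct and }J=j]\ge\nu_j\,p^*\Delta^{1-b},\qquad1-\delta_*\le\sum_j\nu_j\le1.$$
Moreover, $\sum_j\nu_jQ^j$ is at most $2$ if $\phi<1$, and at most $2Q$ if $\phi=1$.

*Proof.* If $\phi=0$, Lemma 4(c) lets us take $\nu_0=1-\delta$ and all other $\nu_j=0$.

Now let the segment be tall. By Lemma 4(b), the hint condition is vacuous: crowded sketches occur only when $\phi=1$, and then $J\ge1$. By Lemma 4(b,c), we always have $f\ge1-\phi$.

First ignore the cap on $J$. Almost surely, an attempt is accepted exactly when $u<f$. Its acceptance probability is $Z/(1+\delta/4)\ge1-\delta$. So the output is correct with probability $p^*\Delta^{1-b}/Z$.

Let $J_1$ count the stages of one attempt, and condition on $(c,r)$. The probability of acceptance with $J_1\ge1$ is $f-(1-\phi)\le f\phi$. Reaching stage $j+1$ requires $|\ln(u'/f)|\le2\delta^j$. This forces $u'=u$ and has probability at most $5f\delta^j$. Since $\sum_{j\ge1}\delta^jQ^{j+1}=o(1)$,
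$$\mathbb E[Q^{J_1}\mathbf 1_{\rm accept}\mid c,r]\le f\,(1+\phi Q+o(1)).$$
Averaging over $(c,r)$, we similarly get
$$\mathbb E[Q^{J_1}\mathbf 1_{\rm reject}]\le\delta Q+o(1)=o(1).$$

Sum the geometric series over the number of rejected attempts. For the true $(c,r)$, the probability of a correct output is at least $q(c)\Delta^{1-b}f$. Hence
$$\mathbb E[Q^J\mid\text{correct}]\le\frac{1+\phi Q+o(1)}{1-o(1)}.$$
This is at most $2$ for $\phi=\delta$, and at most $2Q$ for $\phi=1$. By Markov's inequality, $\Pr[J>J_{\max}\mid\text{correct}]\le2\zeta$.

Since $1/Z\ge1-\zeta$, we may take $\nu_j=(1-\zeta)\Pr[J=j\mid\text{correct}]$ for $j\le J_{\max}$. ∎

## 5. Memory layout and decoding

**Allocation.** Fix a nonconstant segment. Store approximations $\tilde\alpha,\tilde\beta$ of $\alpha,\beta$ with $w+2$ fractional bits. Put $\pi(a)=\lfloor\tilde\alpha a+\tilde\beta F(a)\rfloor$.

Suppose node $v$ consists of gaps $a+1,\dots,a'$ and has parameters $(m,s)$. Define $\lambda_v=\pi(a')-\pi(a)$ and $N_v=N(m,s)$. The numbers $\lambda_v$ are additive over children, and $|\lambda_v-\alpha m-\beta s|\le2$. By Lemma 3(a), for some constant $C_1$,
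$$-2\le\lambda_v-\log N_v\le C_1w.\tag{6}$$

Let $D=(C_1+16)w$. The nodes at depth $d$ are *heavy* if $\alpha\lfloor m_0/B^d\rfloor\ge D+2$, and *light* otherwise. Parents of heavy nodes are heavy. Leaves are light, since $\alpha\le w+1$. A heavy node has $\lambda_v\ge D$. A light node has $\alpha m=O(w)$, so $\lambda_v=O(w)$ by Lemma 3(b).

Give the subtree of $v$ a memory area of $M_v$ bits, where $M_v=\lambda_v-D$ for heavy $v$ and $M_v=0$ for light $v$. Put
$$\rho_v=2^{M_v}/N_v.$$
By (6), $2^{-O(w)}\le\rho_v\le1$, and $\rho_v\le2^{-16w}$ if $v$ is heavy.

A subscript $i$ will refer to the $i$-th child of $v$. The area of $v$ begins with $o=M_v-\sum_iM_i$ *own bits*, followed by the children's areas. If the children are heavy, $o=(b-1)D$. If they are light, $o=M_v\le\sum_i\lambda_i$. In both cases $0\le o=O(Bw)$.

During a descent we maintain the values of $F$ at both ends of the current node. We can then compute $o$ in constant time. Given $T_{i-1}$, we can also compute the address of child $i$'s area, because the sum of the preceding $\lambda_j$ telescopes.

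**Windows.** Given a sketch, define
$$\hat L_i=\begin{cases}iD&\text{if the children are heavy},\\ \tilde\alpha a_i+\tilde\beta\,(\lfloor a_is/m\rfloor+\Delta c_i)&\text{if they are light}.\end{cases}$$
The *window* $I_i$ consists of the positions in $\{1,\dots,o\}$ within distance $D'$ of $\hat L_i$. The value $D'=O(w)$ is fixed after Lemma 7.

**Decoding.** A node receives a *seed* $y\in\{0,1\}^W$, where $W$ is a sufficiently large constant multiple of $w$.

For each depth $d<w$, attempt number $k\le J_{\max}+1$ and index $0\le i\le B$, independently choose a pairwise independent hash function $\mathsf h_{d,k,i}$. All segments share these functions. They occupy $O(w^3)$ bits in total.

A node at depth $d$, with seed $y$ and own bits $z$, runs the sampler with the following random bits in attempt $k$.

* The value $\mathsf h_{d,k,0}(y)$ supplies the sketch (through the alias table), the hint string, and the bits of $u$.
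* For $1\le i\le b$, the value $\mathsf h_{d,k,i}(y,z|_{I_i})$ supplies $r_i$ (if $i<b$) and a seed $y_i$. Here $I_i$ is computed from this attempt's sketch, and $z|_{I_i}$ is padded to a fixed length.

Different quantities use disjoint output bits. The children receive the seeds of the accepted attempt.

If $J=0$, any requested $T_i$ or $y_i$ is available in constant time, and we search by Lemma 5. If $J\ge1$, we can afford to scan all the $T_i$. So a node whose output is correct costs $O(1+B^2J)$ time.

## 6. A correct and fast encoding exists

For a node $v$, the symbols $P,p,p^*,I_i,\hat L_i$ now refer to its true split. Put $\Delta_i=\Delta$ for $i<b$, and $\Delta_b=1$.

We will show that about a $\rho_i$ fraction of the seeds work for child $i$. Producing the true $r_i$ and such a seed should then cost about $\log(\Delta_i/\rho_i)$ bits. The next lemma adjusts these costs so that they line up with the windows.

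**Lemma 7.** There are $\theta_i\in[2^{-O(w)},1]$ with $\prod_i\theta_i=p/p^*$ such that the numbers
$$\ell_i=\log\frac{\Delta_i}{\theta_i\rho_i},\qquad L_i=\ell_1+\dots+\ell_i$$
satisfy $0\le\ell_i=O(w)$ and $|L_i-\hat L_i|=O(w)$.

*Proof.* Put $\xi_i=\lambda_i+2-\log(N_i\Delta_i)$. By (6), $\xi_i\le C_1w+2$.

We claim $\xi_i\ge0$. If $\Delta_i=1$, this follows from (6). Otherwise, $\beta\ge1/(2\gamma)$ and Lemma 3(b) give $s=O(w\gamma m)$. Therefore $\Delta\le\delta^{11}s/\sqrt m\le\gamma\sqrt{k_i}/3$, and (2) proves the claim.

Next,
$$\sum_i\xi_i=\lambda_v-\log N_v+2b-\log p\ \ge\ -\log p.$$
Either $p^*=p$ or $p^*<1$. In both cases $\sum_i\xi_i\ge\log(p^*/p)$. So we can greedily choose $\theta_i\in[2^{-\xi_i},1]$ with product $p/p^*$.

The numbers $\xi_i'=\xi_i+\log\theta_i$ are nonnegative. Their sum is $\lambda_v-\log N_v+2b-\log p^*=O(w)$. Also
$$\ell_i=(\lambda_i-M_i)+2-\xi'_i.$$
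Thus $\ell_i=O(w)$, and $L_i$ is within $O(w)$ of $\sum_{j\le i}(\lambda_j-M_j)$. We have $\ell_i\ge0$ because $\theta_i,\rho_i\le1$.

For heavy children, the last sum is $iD=\hat L_i$. For light children it is $\hat L_i+\tilde\beta r_i+O(1)$. In that case $\beta s=O(Bw)$ and $r_i\le\delta^{11}s$, so $\tilde\beta r_i=O(1)$. ∎

Fix $D'=O(w)$ large enough that $I_i$ contains every own-bit position in $[L_{i-1}-12w,\,L_i+1]$. Put $L=L_b$. Since $2^o\prod_i\rho_i=\rho_v/P$,
$$2^{o-L}=\rho_v/p^*\le2^{4w}\rho_v.\tag{7}$$
If $o>0$, then $v$ is heavy, and so $o\le L-12w$.

**Lemma 8.** For $z,z'\in\{0,1\}^o$, let $\ell(z,z')$ be the sum of $\ell_i$ over the windows $I_i$ on which $z$ and $z'$ differ. Then for every $z$,
$$\sum_{z'\ne z}2^{-\ell(z,z')}\le2o^2\,2^{-12w}.$$

*Proof.* Assume $o>0$. Let $\mathcal U\subseteq(0,L]$ be the union of the real intervals $(j-1,j+12w]$ over the positions $j$ at which $z$ and $z'$ differ. If $(L_{i-1},L_i]$ meets the interval of $j$, then $j\in I_i$. Hence $\ell(z,z')$ is at least the length $|\mathcal U|$.

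Each component of $\mathcal U$ has the form $(j-1,j'+12w]$, and its differing positions lie in $[j,j']$. There are at most $o^{2k}$ possible sets $\mathcal U$ with $k$ components. Each arises from at most $2^{|\mathcal U|-12wk}$ strings $z'$. So the sum is at most $\sum_{k\ge1}(o^22^{-12w})^k\le2o^22^{-12w}$. ∎

Let $G_v(\tau)$ be the set of seeds $y$ for which some content of $v$'s area has both of the following properties when decoding starts at $v$ with seed $y$:

* the output is correct at every internal node of the subtree;
* every downward path from $v$ uses at most $\tau$ stages in total.

The *density* of a set of seeds is its size divided by $2^W$. For a leaf and $\tau\ge0$, the density of $G_v(\tau)$ is $1=\rho_v$.

**Lemma 9.** Let $v$ be an internal node at depth $d$, and let $0\le\tau\le w$ be an integer. Fix all hash functions of depth greater than $d$. Let $\mathrm{err}$ be a nonnegative function that is at least $1$ on negative arguments.

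Suppose $G_i(\tau')$ has density at least $\rho_i(1-\mathrm{err}(\tau'))$ for every child $i$ and all $0\le\tau'\le\tau$. Then, with probability at least $1-2\zeta$ over the hash functions of depth $d$, the density of $G_v(\tau)$ is at least
$$\rho_v\Big(\sum_j\nu_j\big(1-B\,\mathrm{err}(\tau-j)\big)-2\zeta\Big).$$

*Proof.* Write $x_+=\max(x,0)$. For $0\le\tau'\le\tau$, choose $S_i(\tau')\subseteq G_i(\tau')$ of size
$$\big\lceil2^W\theta_i\rho_i\,(1-\mathrm{err}(\tau'))_+\big\rceil.$$
Let $S_i$ be the union of these sets. We take $W$ large enough that $2^{-W}\le\theta_i\rho_i$ and $2^{1-W}\le\zeta^3\rho_v^2$ at all nodes. Then $S_i$ has density at most $4w\theta_i\rho_i$.

Call $(y,z)$ *successful* if the output at $v$ is correct, $J\le\tau$, and each child's seed lies in $S_i(\tau-J)$. Let $X_y$ count the strings $z$ for which $(y,z)$ is successful. The children's areas can be filled independently, so $X_y\ge1$ implies $y\in G_v(\tau)$.

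*First moment.* For fixed $(y,z)$, the execution has exactly the sampler's distribution. The children's seeds are uniform, and they are independent of that execution and of each other. By Lemma 6 and (7),
$$
\begin{aligned}
\mathbb EX_y&\ge2^o\sum_j\nu_j\,p^*\Delta^{1-b}\prod_i\theta_i\rho_i\,(1-\mathrm{err}(\tau-j))_+\\
&\ge\rho_v\sum_j\nu_j\big(1-B\,\mathrm{err}(\tau-j)\big).
\end{aligned}\tag{8}
$$

*Collisions.* Fix $y$. Say that $z$ *matches* attempt $k$ if, for every $i$, the value $\mathsf h_{d,k,i}(y,z|_{I_i})$ gives the true $r_i$ and a seed in $S_i$. This definition uses the windows of the true sketch. A successful $z$ matches its accepted attempt.

The $i$-th condition holds with probability at most $4w\,2^{-\ell_i}$. Let $z\ne z'$. The probability that they match two specified different attempts is at most $(4w)^{2B}2^{-2L}$. By pairwise independence, the probability that both match one specified attempt is at most $(4w)^{2B}2^{-L-\ell(z,z')}$.

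If $o>0$, Lemma 8 and (7) therefore give
$$
\begin{aligned}
\mathbb E[X_y(X_y-1)]&\le w^2(4w)^{2B}\,2^{o-L}\big(2^{o-L}+2o^22^{-12w}\big)\\
&\le3o^2w^2(4w)^{2B}\,2^{-8w}\rho_v\ \le\ \zeta^2\rho_v.
\end{aligned}\tag{9}
$$
If $o=0$, the left side is zero.

*Concentration.* For $y\ne y'$, the executions on $(y,z)$ and $(y',z')$ are independent. Indeed, their values under the functions $\mathsf h_{d,k,0}$ are independent. Conditional on those values, every other function is evaluated at two fixed distinct arguments. So the variables $X_y$ are pairwise uncorrelated.

Since $X_y^2\le1+2X_y(X_y-1)$, each has variance at most $2$. By Chebyshev's inequality, their average is at least the bound (8) minus $\zeta\rho_v$, except with probability $2^{1-W}/(\zeta\rho_v)^2\le\zeta$.

By (9) and Markov's inequality, the average of $X_y(X_y-1)$ is at most $\zeta\rho_v$, except with probability $\zeta$. The lemma follows from $\mathbf 1[X_y\ge1]\ge X_y-X_y(X_y-1)$. ∎

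**Lemma 10.** With probability $1-o(1)$ over the hash functions, every nonconstant segment $Y$ has an encoding of at most $H(Y)+3w+1$ bits with worst-case query time $O(t)$. This count excludes a header of an absolute constant number of words.

*Proof.* For each segment define $\mathrm{err}_d(\tau)=A_dQ^{-\tau}+E_d$, where $A_h=1$, $E_h=0$, and
$$E_d=BE_{d+1}+2\delta_*,\qquad A_d=\begin{cases}2BQ\,A_{d+1}&\text{if a node at depth $d$ has }\phi=1,\\2B\,A_{d+1}&\text{otherwise}.\end{cases}$$

Reveal the hash functions from the deepest level upward. By Lemma 6 and $2\zeta\le\delta_*$,
$$\sum_j\nu_j\big(1-B\,\mathrm{err}_{d+1}(\tau-j)\big)-2\zeta\ \ge\ 1-\mathrm{err}_d(\tau).$$
So Lemma 9 shows inductively that $G_v(\tau)$ has density at least $\rho_v(1-\mathrm{err}_d(\tau))$, for every node $v$ at depth $d$ and all $0\le\tau\le w$. All segments together have $O(n)$ nodes. The total failure probability is therefore $O(nw\zeta)=o(1)$.

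At the root, $E_0\le2\delta_*B^h\le1/4$. For a short segment this holds because $B^h\le B^{B^2}=Q^{o(1)}$. For a tall segment it holds because $B^h\le Bm_0\le2^{2w}$.

Only $O(\log_Bw)=O(1)$ depths contain nodes with $m<w^4$. Hence $A_0\le(2B)^hQ^{O(1)}$. Put
$$\tau^*=\lceil\log_Q(4A_0)\rceil=O(1+h\log B/B^3)\le w.$$
Then $G_{\rm root}(\tau^*)$ has density at least $\rho_{\rm root}/2$.

It remains to specify a root seed cheaply. Take one more shared pairwise independent hash function, with values in $\{0,1\}^W$. Apply it to all integers of $\lceil\log(1/\rho_{\rm root})\rceil+3w$ bits. The expected number of values in $G_{\rm root}(\tau^*)$ is at least $1/(2\zeta)$. By Chebyshev's inequality there is at least one, except with probability $2\zeta$ per segment.

Store such an integer and the corresponding memory content. This takes at most $\log N_{\rm root}+3w+1$ bits. The number $N_{\rm root}$ counts the strings with the same length and number of ones as $Y$, so $\log N_{\rm root}\le H(Y)$.

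The header holds $m_0$, $F(m_0)$, $\tilde\alpha$, $\tilde\beta$, $h$, the number of heavy depths, the complement flag, and the length of the stored integer.

In a short segment no stage is ever run, so a query takes time $O(h)$. In a tall segment it takes time $O(h+B^2\tau^*)=O(h+B^2)=O(h)$. Finally, $h=O(t)$. ∎

## 7. Proof of Theorem 1

**Assembly.** Fix hash functions for which Lemma 10 holds, and concatenate the segment encodings. For each segment, store its header, a pointer to its encoding, and the numbers of ones and zeros before it and inside it. Store a pointer to each block's data.

In each block, store three fusion trees on its segments. They are keyed by starting position, by number of preceding ones, and by number of preceding zeros. Among equal keys, keep the last segment. Given the block, these trees find the segment relevant to any query in $O(t)$ time.

This information, together with the $3w+1$ extra bits of Lemma 10, occupies an absolute constant number of words per segment. That number does not depend on $C_1$, $D$, $D'$ or $W$. We can therefore fix $C_0$ first, so that each segment $Y$ costs at most $H(Y)+\kappa$ bits in all.

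A select query finds its block by division. For rank and select$_0$, store linear-space predecessor structures [PT06] on the $n'$ block boundaries, keyed by position and by number of preceding zeros. Perfect hashing [FKS84] maps each key to the last block with that key.

These structures use $O(n')$ words. When $n$ is replaced by $n'$ in the formula for $\mathrm{pred}$, only the second term can increase, and it increases by $O(\log(t+2))$. So the block is found in time $O(t+\mathrm{pred}(n,U))$.

By (3), the total space apart from the table is
$$\log\binom Un+O(wn')+O(w^3)\ \le\ \log\binom Un+\frac n{w^t}+O(w^3).$$

**Construction.** The segmentation is found by dynamic programming. So are the maxima defining $\bar p$, because $P$ is a product of factors that each involve two consecutive $r_i$. Both computations take time $2^{O(w)}$, as do the remaining tables.

Now choose the hash functions at random and follow Lemma 9 from the leaves upward. For each seed and attempt, list the matching strings $z$. The windows are intervals of length $O(w)$, so a left-to-right dynamic program lists them in time $2^{O(w)}$, plus $2^{O(w)}$ per string. When $o>0$, their expected number is at most $(4w)^B2^{o-L}\le1$.

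Run the sampler on each listed string, and record the successful seeds with witnesses. Lemma 9's proof bounds exactly these recorded sets, so they can replace the sets $G_v(\tau)$ in the induction. If a density bound or the root search fails, restart with new hash functions. The expected total time is $2^{O(w)}$.

**Cell-probe model.** The table is part of the query algorithm. To remove the hash descriptions we use Newman's argument [New91]. For each input, a random choice of all the hash functions works with probability at least $1/2$. There are at most $2^U$ inputs. So some fixed list of $U+1$ choices contains a working choice for every input. Build this list into the query algorithm and store an index into it, using $O(w)$ bits. The redundancy becomes $n/w^t+O(w)$. ∎
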